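\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sres}{\operatorname{Sres}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Ot}{\widetilde O}
\def\K{{\mathbb K}}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Resultants in almost linear time]{Resultants and Polynomial Systems with Multiple Roots in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fixed $n$, we show that the resultant of $n+1$ forms of degree at most $d$ over a finite field $\F_q$ can be computed with $O(d^{n+\varepsilon}(\log q)^{1+\varepsilon})$ bit operations, which is almost linear in the input size. The same bound holds for finding all the zeros, with their multiplicities, of $n$ forms that define a finite subset of $\PP^n$. No genericity is assumed. For large $n$, the previous bounds were nearly quadratic in $d^n$. We also obtain almost optimal algorithms for bivariate resultants and subresultants. The main tool is a softly linear division algorithm modulo a complete intersection, which uses no Gr\"obner basis.
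\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be a field, let $f,g\in\K[y]$ be monic, and let $\Omega$ be the multiset of the $m=\deg f$ roots of $f$. Poisson's formula $\Res(f,g)=\prod_{a\in\Omega}g(a)$ holds whatever the multiplicities are. When the roots are simple, Sylvester \cite{Syl} extended it to the subresultants of order $k<\min\{\deg f,\deg g\}$:
\begin{equation}\label{sylv}
\Sres_k(f,g)=(-1)^{k(m-k)}\sum_{\Omega'\subset\Omega,\ |\Omega'|=k}\frac{\prod_{a\notin\Omega'}g(a)\,\prod_{a\in\Omega'}(y-a)}{\prod_{a\in\Omega',\,a'\notin\Omega'}(a-a')}.
\end{equation}
D'Andrea, Krick, Szanto and Valdettaro \cite{DKSV} found a version of \eqref{sylv} for arbitrary multiplicities. Poisson's formula also extends to several variables. If $F_1,\dots,F_{n+1}\in\K[x_1,\dots,x_{n+1}]$ are forms of degrees $d_1,\dots,d_{n+1}\ge1$, and the resultant $r$ of the restrictions of $F_1,\dots,F_n$ to $x_{n+1}=0$ is not zero, then
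\begin{equation}\label{poisson}
\Res(F_1,\dots,F_{n+1})=r^{d_{n+1}}\prod_{\xi}F_{n+1}(\xi,1)^{\mu(\xi)}.
\end{equation}
Here $(\xi:1)$ runs over the common zeros of $F_1,\dots,F_n$, and $\mu(\xi)$ is the intersection multiplicity \cite{Jou}, \cite[Ch.~3]{CLO}.

If the degrees are at most $d$ and $n$ is fixed, the input has $O(d^n)$ coefficients and the product in \eqref{poisson} has at most $d^n$ factors. This suggests that resultants can be computed, and systems can be solved, in time close to $d^n$. For $n=1$ this is achieved by the fast Euclidean algorithm \cite[Ch.~11]{GG}. For $n=2$ and finite fields, almost linear algorithms are known for generic bivariate resultants \cite{HLres} and for the elimination ideal of two coprime polynomials \cite{Vil23}. For general $n$, the best bounds we know are nearly quadratic in $d^n$ \cite{CKL,HLexp}.

We prove that time close to $d^n$ suffices over finite fields, for every fixed $n$ and every multiplicity structure.

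Throughout, $n\ge1$ and $\varepsilon>0$ are fixed and the implied constants depend on them. The notation $\Ot(X)$ stands for $X(\log X)^{O(1)}$. A field $\F_q$ is given as $\F_p[Z]/(\varphi)$, polynomials are given densely, and bit operations are counted on a random access machine. A Las Vegas algorithm always returns a correct answer, and its cost is its expected cost.

\begin{theorem}\label{main}
There is a Las Vegas algorithm that, given $n+1$ forms of degrees between $1$ and $d$ in $\F_q[x_1,\dots,x_{n+1}]$, computes their resultant with
\begin{equation}\label{cost}
O\big(d^{\,n+\varepsilon}(\log q)^{1+\varepsilon}\big)
\end{equation}
bit operations.
\end{theorem}

\begin{theorem}\label{solve}
There is a Las Vegas algorithm of cost \eqref{cost} for the following problem. The input consists of $n$ forms of degrees between $1$ and $d$ in $\F_q[x_1,\dots,x_{n+1}]$, with finitely many common zeros in $\PP^n(\overline{\F}_q)$. The output consists of an extension $\K/\F_q$ of degree $O(1+\log d)$ and polynomials $\chi,W_1,\dots,W_{n+1}\in\K[T]$ such that
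$$\theta\longmapsto\big(W_1(\theta):\dots:W_{n+1}(\theta)\big)$$
is a bijection from the roots of $\chi$ to the common zeros, and the multiplicity of each root equals the intersection multiplicity of its image.
\end{theorem}

Both results are optimal up to $\varepsilon$, since the input has size $\Theta(d^n\log q)$ when all degrees equal $d$. Returning to subresultants, we obtain the following.

\begin{theorem}\label{biv}
Let $f,g\in\F_q[x,y]$ have total degrees $d_1,d_2\le d$. There are Las Vegas algorithms for the following tasks.
\begin{enumerate}
\item If $f$ and $g$ are coprime, compute $\Res_y(f,g)\in\F_q[x]$ with $O(d^{2+\varepsilon}(\log q)^{1+\varepsilon})$ bit operations.
\item If $f$ and $g$ are monic in $y$ of degrees $d_1$ and $d_2$, their forms of top degree are coprime, and $1\le k<\min\{d_1,d_2\}$, compute the subresultant $\Sres_k(f,g)\in\F_q[x,y]$ with respect to $y$ with $O(k\,d^{2+\varepsilon}(\log q)^{1+\varepsilon})$ bit operations.
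\end{enumerate}
\end{theorem}

For generic polynomials of degree $d$ and $k\le d/2$, the output in (2) has $\Theta(kd^2)$ coefficients. The hypothesis in (2) only concerns the line at infinity, so the affine intersections may have any multiplicities.

Over other fields the method gives an exponent below $2$. Let $\omega>2$ be the exponent of a bilinear matrix multiplication algorithm. Normal position is defined in Section~\ref{s2}. When the resultant is nonzero, it holds after a generic linear change of variables.

\begin{theorem}\label{alg}
Let $\K$ have characteristic $0$ or greater than $d^n$. The resultant of $n+1$ forms of degrees between $1$ and $d$ in normal position can be computed with $\Ot(d^{\,n(\omega+1)/2})$ operations in $\K$.
\end{theorem}

The following toy system shows the kind of degeneracy that is allowed.

\begin{example}\label{ex1}
Take $F_1=x_1^2-x_2x_3$, $F_2=x_2^2$ and $F_3=x_1+cx_3$. The forms $F_1,F_2$ have the single zero $(0:0:1)$, of multiplicity $4$, and \eqref{poisson} gives the resultant $c^4$. Our algorithm recovers this value from the power sums $4c^k$ of the values of $F_3$. In characteristic $2$ these sums vanish, and we compute them modulo a small power of $2$ instead.
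\end{example}

Section~\ref{s2} contains the division algorithm, which is the main new ingredient. Section~\ref{s3} combines it with residues and with the evaluation method of Kedlaya and Umans \cite{KU} to prove Theorems~\ref{main}, \ref{solve} and~\ref{alg}. Theorem~\ref{biv} is proved in Section~\ref{s4}, and Section~\ref{s5} discusses earlier work. Two technical lemmas are proved in the Appendix.

\section{Division modulo a complete intersection}\label{s2}

In this section $R$ is either a field $\K$, or a Galois ring $(\Z/p^\kappa\Z)[Z]/(\tilde\varphi)$ with residue field $\K=\F_q$, where $\tilde\varphi$ is a monic lift of $\varphi$. Let $F_1,\dots,F_{n+1}\in R[x_1,\dots,x_{n+1}]$ be forms of degrees $d_i\in\{1,\dots,d\}$. We write $P_j(E)$ for the module of polynomials in $x_1,\dots,x_j$ of degree at most $E$. It is zero if $E<0$.

\begin{definition}\label{tower}
For $0\le j\le n$, set
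\begin{gather*}
F_i^{[j]}=F_i(x_1,\dots,x_j,0,\dots,0),\qquad f_i^{[j]}=F_i(x_1,\dots,x_j,1,0,\dots,0),\\
I_j=(f_1^{[j]},\dots,f_j^{[j]}),\qquad A_j=R[x_1,\dots,x_j]/I_j,\qquad \rho_j=\sum_{i\le j}(d_i-1),
\end{gather*}
and let $a_j\in A_j$ be the class of $f_{j+1}^{[j]}$. Let $r_j\in\K$ be the image of $\Res(F_1^{[j]},\dots,F_j^{[j]})$, with $r_0=1$, and let $r_{n+1}\in\K$ be the image of $\Res(F_1,\dots,F_{n+1})$. The forms are in \emph{normal position} if $r_1\cdots r_n\neq0$.
\end{definition}

Thus $F_i^{[j]}$ is the component of degree $d_i$ of $f_i^{[j]}$, and setting $x_j=1$ in $F_i^{[j]}$ gives $f_i^{[j-1]}$. Normal position involves only $F_1,\dots,F_n$, and it puts no restriction on multiplicities.

We recall three standard facts. If $r_j\ne0$, then $F_1^{[j]},\dots,F_j^{[j]}$ is a regular sequence over $\K$. Hence it is a regular sequence over $R$, with free quotient of Hilbert series $\prod_{i\le j}(1+t+\dots+t^{d_i-1})$. Its syzygies are the Koszul ones, and these lift to the $f_i^{[j]}$. It follows that:
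\begin{enumerate}
\item[(a)] $A_j$ is free of rank $d_1\cdots d_j$, and $P_j(\rho_j)\to A_j$ is surjective.
\item[(b)] If $v\in I_j\cap P_j(t)$, then the component of degree $t$ of $v$ lies in the ideal $(F_1^{[j]},\dots,F_j^{[j]})$.
\end{enumerate}
Moreover, \eqref{poisson} reads as follows.
\begin{enumerate}
\item[(c)] $r_{j+1}=r_j^{d_{j+1}}\det(a_j)$ in $\K$, where $a_j$ acts on $A_j$ by multiplication.
\end{enumerate}
So if $r_jr_{j+1}\ne0$, then $a_j$ is a unit. We denote by $b_j\in P_j(\rho_j)$ any representative of its inverse.

A \emph{linear program} is a straight-line program whose steps are additions, subtractions and multiplications by precomputed elements of $R$. By Kronecker substitution and \cite{CK}, multiplication by a given polynomial in a fixed number of variables has a linear program of softly linear length. A linear program for a map yields one for the transposed map, whose length is at most a constant times the original length plus the number of inputs and outputs \cite[Ch.~13]{BCS}.

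\begin{proposition}\label{div}
Assume that $r_1\cdots r_j\ne0$ and that $b_0,\dots,b_{j-1}$ are given. For $-1\le e\le E$ there is a linear map
$$\Div_{j,e}:P_j(E)\to\bigoplus_{i=1}^jP_j(E-d_i),\qquad v\mapsto(q_1,\dots,q_j),$$
such that
$$v\in P_j(e)+I_j\quad\Longrightarrow\quad v-\sum_{i=1}^jq_if_i^{[j]}\in P_j(e).$$
A linear program for it can be built and run with $\Ot((E+d)^j)$ operations in $R$.
\end{proposition}

Nothing is claimed about the remainder when $v\notin P_j(e)+I_j$. This freedom, together with the parameter $e$, is what allows an induction on $j$.

\begin{proof}
For $j=0$ there is nothing to compute. Let $j\ge1$.

\emph{Step 1: forms.} For each $t\ge0$ we construct a linear map $S_t$. It sends a form $u$ of degree $t$ in $x_1,\dots,x_j$ to forms $w_1,\dots,w_j$ of degrees $t-d_i$, and it satisfies $u=\sum w_iF_i^{[j]}$ whenever $u\in(F_1^{[j]},\dots,F_j^{[j]})$. A prime will denote the substitution $x_j=1$.
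\begin{itemize}
\item If $t<d_j$, set $w_j'=0$. Otherwise apply $\Div_{j-1,\,t-d_j}$ to $b_{j-1}u'$, and let $w_j'$ be the part of degree at most $t-d_j$ of the remainder.
\item Apply $\Div_{j-1,-1}$ to $u'-w_j'f_j^{[j-1]}\in P_{j-1}(t)$, and call the quotients $w_1',\dots,w_{j-1}'$.
\item Homogenize each $w_i'$ to degree $t-d_i$ with respect to $x_j$.
\end{itemize}
Suppose that $u=\sum\tilde w_iF_i^{[j]}$ with forms $\tilde w_i$ of degrees $t-d_i$. Then $b_{j-1}u'\equiv\tilde w_j'$ modulo $I_{j-1}$, and $\tilde w_j'\in P_{j-1}(t-d_j)$. By induction, the remainder in the first item has degree at most $t-d_j$. So the truncation removes nothing, and $w_j'\equiv\tilde w_j'$. This congruence also holds when $t<d_j$, since both sides are zero. Therefore $u'-w_j'f_j^{[j-1]}\in I_{j-1}$, and the second item has remainder zero. Homogenizing gives $u=\sum w_iF_i^{[j]}$. The cost of $S_t$ is $\Ot((t+d)^{j-1})$.

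\emph{Step 2: polynomials.} Let $v_t$ be the component of degree $t$ of $v$, and let $f_{i,k}$ be the component of degree $d_i-k$ of $f_i^{[j]}$. For $t=E,E-1,\dots,e+1$, set
\begin{equation}\label{online}
u_t=v_t-\sum_{i=1}^j\sum_{s>t}w_{i,s}f_{i,s-t},\qquad (w_{1,t},\dots,w_{j,t})=S_t(u_t).
\end{equation}
We return $q_i=\sum_tw_{i,t}$, which depends linearly on $v$.

Assume $v\in P_j(e)+I_j$, and put $v^{(t)}=v-\sum_i\sum_{s>t}w_{i,s}f_i^{[j]}$. We show by descending induction that $\deg v^{(t)}\le t$ for $e\le t\le E$. This is clear for $t=E$. If it holds for some $t>e$, then $v^{(t)}$ differs from an element of $I_j\cap P_j(t)$ by a polynomial of degree at most $e$. Its component of degree $t$ is $u_t$, which therefore lies in $(F_1^{[j]},\dots,F_j^{[j]})$ by (b). Step 1 gives $u_t=\sum_iw_{i,t}F_i^{[j]}$, so $\deg v^{(t-1)}\le t-1$. The case $t=e$ is the required property.

\emph{Step 3: cost.} The calls to the maps $S_t$ cost $\Ot((E+d)^j)$ in total. We form the sums in \eqref{online} by divide and conquer, as in relaxed multiplication \cite{Hoe}. Consider an interval of $L$ values of $t$ with largest element $s_0$, and suppose that the terms with $s>s_0$ have already been subtracted. We process its upper half recursively, subtract the contribution of the upper half from the lower half, and process the lower half recursively. With a new variable $z$, that contribution is read from the coefficients of
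$$\sum_{i=1}^j\Big(\sum_{s\text{ in the upper half}}w_{i,s}'z^{s_0-s}\Big)\Big(\sum_{k<L}f_{i,k}'z^k\Big).$$
These are products by known polynomials, with degrees less than $L$ in $z$ and at most $E+d$ in $x_1,\dots,x_{j-1}$. They cost $\Ot(L(E+d)^{j-1})$. Each of the $O(\log(E+2))$ levels of the recursion therefore costs $\Ot((E+d)^j)$.
\end{proof}

We represent the elements of $A_j$ by polynomials in $P_j(\rho_j)$. By (a), the choice $e=\rho_j$ reduces any polynomial to such a representative, so \emph{a product in $A_j$ costs $\Ot(d^j)$ operations}. Representatives are not unique: in Example~\ref{ex1}, the polynomial $x_1^2-x_2\in P_2(\rho_2)$ represents zero. The choice $e=-1$ provides a zero test at the same cost, since the remainder vanishes exactly when $v\in I_j$.

\section{Application to resultants and polynomial systems}\label{s3}

\subsection{Traces}

We keep the hypotheses of Proposition~\ref{div}. Let $\lambda_0$ be the identity of $A_0=R$. For $j\ge1$ and $v\in P_j(\rho_j)$ with component $u$ of degree $\rho_j$, define
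\begin{equation}\label{lambda}
\lambda_j(v)=\lambda_{j-1}\big(b_{j-1}\cdot u|_{x_j=1}\big).
\end{equation}
This is the global residue. The next lemma is classical \cite{SS}, and we include a proof in order to justify the recursion \eqref{lambda}.

\begin{lemma}\label{res}
Formula \eqref{lambda} defines a linear form on $A_j$ that vanishes on $P_j(\rho_j-1)$. The pairing $(v,w)\mapsto\lambda_j(vw)$ is nondegenerate, and
$$\Tr_{A_j/R}(v)=\lambda_j(J_jv),\qquad J_j=\det\big(\partial f_i^{[j]}/\partial x_k\big)_{i,k\le j}.$$
\end{lemma}

\begin{proof}
We use induction on $j$. If $v\in I_j\cap P_j(\rho_j)$, then $u=\sum w_iF_i^{[j]}$ by (b). So $b_{j-1}u|_{x_j=1}$ is congruent to $w_j|_{x_j=1}$, whose degree is at most $\rho_j-d_j=\rho_{j-1}-1$. Hence $\lambda_j(v)=0$, and $\lambda_j$ is well defined on $A_j$. It clearly vanishes on $P_j(\rho_j-1)$.

Next, let $c=(c_{ik})$ be a matrix of forms of degrees $d_i-1$ with $F_i^{[j]}=\sum_kc_{ik}x_k$. We claim that $\lambda_j(\det c)=1$. By Cramer's rule,
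$$x_j\det c\equiv F_j^{[j]}\det(c_{ik})_{i,k<j}\pmod{F_1^{[j]},\dots,F_{j-1}^{[j]}}.$$
So $\lambda_j(\det c)$ is the value of $\lambda_{j-1}$ on this minor at $x_j=1$. The component of degree $\rho_{j-1}$ of that polynomial is the minor at $x_j=0$, which is a determinant of the same kind at level $j-1$. The claim follows by induction.

Finally, write $f_i^{[j]}(y)-f_i^{[j]}(x)=\sum_k\theta_{ik}(x,y)(y_k-x_k)$ with $\deg\theta_{ik}<d_i$, and let $\Theta=\det(\theta_{ik})$. Then $\Theta(x,x)=J_j$. The part of $\Theta$ of degree $\rho_j$ in $y$ is $\det c(y)$ for a matrix $c$ as above. Writing $\Theta=\sum_l\alpha_l(x)\beta_l(y)$, we get $\sum_l\alpha_l\lambda_j(\beta_l)=1$. By Cramer's rule $(y_k-x_k)\Theta=0$ in $A_j\otimes A_j$, so $v(y)\Theta=v(x)\Theta$ for every $v$. Applying $\lambda_j$ in the variables $y$ gives
$$v=\sum_l\alpha_l\,\lambda_j(\beta_lv)\qquad(v\in A_j).$$
This proves nondegeneracy, and it shows that $\Tr(v)=\sum_l\lambda_j(\beta_lv\alpha_l)=\lambda_j(J_jv)$.
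\end{proof}

By Proposition~\ref{div}, the form $\lambda_j$ has a linear program of length $\Ot(d^j)$. The Jacobian $J_j$ is computed within the same bound.

\subsection{Characteristic polynomials}

Now let $\K=\F_q$. We may assume that $q\ge Cd^{2n}$ for a large constant $C$. Otherwise we pass to the smallest extension of at least this size, which has degree $O(1+\log d)$ and is constructed in expected time polynomial in $\log d$ \cite[Ch.~14]{GG}. We lift the input arbitrarily to the Galois ring $R$ with
$$\kappa=1+\lfloor\log_pd^n\rfloor\cdot\lceil\log_2(d^n+1)\rceil.$$
An operation in $R$ costs $\Ot(\log|R|)$ bit operations, and $\log|R|=O((1+\log d)^2\log q)$.

We need two lemmas, both proved in the Appendix. The first is due to Kedlaya and Umans \cite{KU}. The second is a crude form of a known result; see \cite{BGPS}.

\begin{lemma}\label{eval}
Fix $m$. Given $N$ points of $R^m$, consider the linear map that evaluates at these points a polynomial of degree less than $\delta$ in each of $m$ variables. This map and its transpose can each be applied with $\Ot(\delta^4(\delta^m+N)\log|R|)$ bit operations.
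\end{lemma}

\begin{lemma}\label{newton}
Let $M$ be a square matrix over $R$ of size $D\le d^n$. Its characteristic polynomial modulo $p$ can be computed from $\Tr(M),\dots,\Tr(M^D)$ with $\Ot(D\log|R|)$ bit operations.
\end{lemma}

\begin{proposition}\label{ops}
Assume that $j\le n$, that $r_1\cdots r_j\neq0$, and that $b_0,\dots,b_{j-1}$ are given. For $v,w\in A_j$, each of the following can be computed within the bound \eqref{cost}:
\begin{enumerate}
\item $h(v)$, for a given $h\in R[T]$ of degree at most $d^j$;
\item the sequence $\lambda_j(wv^k)$, for $0\le k\le d^j$;
\item the characteristic polynomial $\chi_v\in\K[T]$ of $v$ modulo $p$;
\item the inverse of $v$ in $A_j$, if $\chi_v(0)\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Fix an integer $m>n(n+4)/\varepsilon$ and let $\delta=\lceil(d^j+1)^{1/m}\rceil$. By repeated squaring, compute representatives $v_l\in P_j(\rho_j)$ of $v^{\delta^l}$ for $0\le l<m$. Writing exponents in base $\delta$ gives a polynomial $H$, of degree less than $\delta$ in each of $m$ variables, such that $h(T)=H(T,T^\delta,\dots,T^{\delta^{m-1}})$. The polynomial $H(v_0,\dots,v_{m-1})$ represents $h(v)$ and has degree at most $E=m\delta\rho_j$.

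Choose a set $\Gamma\subset R$ of $E+1$ elements that are distinct modulo $p$. This is possible by our assumption on $q$. Evaluate the $v_l$ on the grid $\Gamma^j$, which gives $(E+1)^j$ points of $R^m$. Then perform three linear maps:
\begin{itemize}
\item evaluate $H$ at these points, by Lemma~\ref{eval};
\item interpolate on $\Gamma^j$ and keep the terms of total degree at most $E$;
\item reduce to $P_j(\rho_j)$, by Proposition~\ref{div}.
\end{itemize}
Evaluation and interpolation on the grid are done one variable at a time, and have linear programs of length $\Ot((E+1)^j)$ \cite[Ch.~10]{GG}. Since $\delta^m=O(d^n)$ and $\delta=O(d^{n/m})$, the total cost is $\Ot(d^{\,n+n(n+4)/m}\log|R|)$, which is within \eqref{cost}.

(2) These numbers are the coefficients of the linear form $h\mapsto\lambda_j(w\,h(v))$. This form is the composition of the maps in (1), the multiplication by $w$, and $\lambda_j$. We apply the transposes of these maps in reverse order. The evaluation map is handled by Lemma~\ref{eval}, and all the others are given by linear programs.

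(3) By Lemma~\ref{res}, item (2) with $w=J_j$ gives the traces of the powers of $v$. Now apply Lemma~\ref{newton}.

(4) By the Cayley--Hamilton theorem and (1), we obtain $b$ with $bv\equiv1$ modulo $p$. Then $\lceil\log_2\kappa\rceil$ iterations of $b\leftarrow b(2-bv)$ give the inverse over $R$.
\end{proof}

The same operations are available in $A_j\otimes\K$, by lifting the input and reducing the output.

\subsection{Resultants in normal position}\label{s33}

For $j=0,1,\dots,n$ in turn, we compute $\chi_{a_j}$ by Proposition~\ref{ops}, and then $r_{j+1}$ by (c). If $j<n$, we stop with failure when $r_{j+1}=0$, and otherwise we compute $b_j$. Each stage uses only the inverses found at earlier stages. Thus, within the bound \eqref{cost}, we decide whether the forms are in normal position. If they are, we obtain $b_0,\dots,b_{n-1}$ and the resultant $r_{n+1}$.

Suppose that $F_1,\dots,F_n$ have finitely many common zeros, as is the case when $r_{n+1}\neq0$. Then $F_1,\dots,F_j$ define a set of dimension $n-j$, which a generic linear space of dimension $j-1$ does not meet. After a substitution $x\mapsto Gx$, the quantity $r_j$ is therefore a nonzero polynomial of degree at most $nd^n$ in the entries of $G$, for each $j\le n$. So a uniformly random matrix $G$ over $\K$ is invertible and gives normal position with probability at least $3/4$.

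The substitution multiplies the resultant by $(\det G)^{d_1\cdots d_{n+1}}$. It costs $\Ot(d^n)$ operations, because it factors into $O(1)$ permutations, scalings and shears, and a shear amounts to $O(d^{n-1})$ univariate Taylor shifts.

\begin{proof}[Proof of Theorem~\ref{alg}]
We run the same procedure with $R=\K$, using the method of Brent and Kung \cite{BK} for item (1) of Proposition~\ref{ops}. Let $s=\lceil(d^j+1)^{1/2}\rceil$, and compute $1,v,\dots,v^s$. Write $h=\sum_{l<s}h_l(T)T^{sl}$ with $\deg h_l<s$. All the $h_l(v)$ are obtained by multiplying an $s\times s$ matrix by an $s\times O(s^2)$ matrix, and $h(v)$ then follows from $s$ multiplications by $v^s$. This is a linear program in $h$ of length $\Ot(s^{\omega+1})$, and its transpose gives item (2). The iteration in the proof of Lemma~\ref{newton} works over $\K$, because it only divides by integers between $1$ and $d^n$. Item (4) follows from the Cayley--Hamilton theorem.
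\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{solve}]
We describe one round of the algorithm. It has cost \eqref{cost}, and it either returns a verified answer or fails. Choose random coordinates, and fail unless they give normal position. Let $A=A_n\otimes\K$, $\lambda=\lambda_n$ and $D=d_1\cdots d_n$. Then $A\otimes\overline\K$ is the product of the local algebras $A_\xi$ of the zeros, with idempotents $e_\xi$, and
$$\chi_v=\prod_\xi(T-v(\xi))^{\mu(\xi)}\qquad(v\in A).$$

For $v\in A$ we first compute $v^\circ=\sum_\xi v(\xi)e_\xi$. Let $\sigma$ be the squarefree part of $\chi_v$. Then $\sigma(v)^D=0$, and $\sigma'(v)$ is a unit. The step $v\leftarrow v-\sigma(v)/\sigma'(v)$ does not change the values $v(\xi)$, and it replaces $\sigma(v)$ by a multiple of its square.After $\lceil\log_2D\rceil$ steps we have $\sigma(v)=0$. Since $\sigma$ is separable, $v$ is then a scalar in each $A_\xi$, so it equals $v^\circ$.

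Each step is covered by Proposition~\ref{ops}. Computing $\sigma$ takes $\Ot(D)$ field operations and, if $p\le D$, also $O(D)$ extractions of $p$-th roots \cite[Ch.~14]{GG}. A $p$-th root is a modular composition over $\F_p$ with $Z^{1/p}$, and $Z^{1/p}$ is obtained from $Z^p$ by $O(\log\log q)$ modular compositions. Each composition costs $O((\log q)^{1+\varepsilon})$ for any fixed $\varepsilon>0$ \cite[\S7]{KU}, so we remain within \eqref{cost}.

Now choose random $c_1,\dots,c_n\in\K$ and a random $w\in P_n(\rho_n)$ over $\K$. Put $u=\sum c_ix_i^\circ$ and $\chi=\chi_u$, and let $Q$ be the squarefree part of $\chi$. For every $v\in A$,
$$\sum_{k\ge0}\lambda(wv^\circ u^k)\,T^{-k-1}=\sum_\xi\frac{v(\xi)\,\lambda(we_\xi)}{T-u(\xi)}=\frac{N_v(T)}{Q(T)},$$
and the polynomial $N_v$ is obtained from the first $D$ terms of the series. By Lemma~\ref{res}, each $\lambda(we_\xi)$ is a nonzero linear function of $w$. Hence, with probability at least $1-D^2/q$, the values $u(\xi)$ are distinct and the $\lambda(we_\xi)$ are all nonzero. In that case $N_1$ is invertible modulo $Q$, and $V_v=N_v/N_1\bmod Q$ satisfies
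\begin{equation}\label{check}
V_v(u)=v^\circ.
\end{equation}

We compute $V_v$ for $v=x_1,\dots,x_n$ and test \eqref{check} in $A$. The round fails if $N_1$ is not invertible or if a test fails. If all tests succeed, then $\xi_i=V_{x_i}(u(\xi))$ for all $i$ and $\xi$. So $u$ separates the zeros, and $\chi$ has the right multiplicities. We return $\chi$ and the vector $(V_{x_1},\dots,V_{x_n},1)$, transformed back to the original coordinates. A round succeeds with probability at least $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that no $F_i$ is zero. We alternate two attempts until one of them succeeds.

The first attempt chooses random coordinates and runs the procedure of Section~\ref{s33}. If it reaches normal position, it returns the exact resultant. When the resultant is nonzero, this happens with probability at least $3/4$.

The second attempt looks for a common zero. For each $k=0,\dots,n-1$, choose $k$ random linear forms, and skip this $k$ if they are dependent. Let $\Lambda\cong\PP^{n-k}$ be their zero set. Choose random linear combinations $G_1,\dots,G_{n-k}$ of the forms $x_l^{d-d_i}F_i$. Run one round of the previous algorithm for the restrictions of $G_1,\dots,G_{n-k}$ to $\Lambda$. In this round, also compute $V_v$ and test \eqref{check} when $v$ is the class of any of the dehomogenized $F_i$. If the round succeeds and these $n+1$ polynomials $V_v$ have a common root with $Q$, then the $F_i$ have a common zero, and we return $0$.

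Suppose that the resultant is zero, and let $k<n$ be the dimension of the common zero set $X$. Each linear form cuts down the dimension of the current section of $X$ unless it vanishes on one of at most $d^n$ components, and this has probability at most $d^n/q$. So with probability close to $1$, the set $X\cap\Lambda$ is finite, and it is always nonempty. The forms $x_l^{d-d_i}F_i$ then have no common component of positive dimension on $\Lambda$. The same estimate shows that $G_1,\dots,G_{n-k}$ have finitely many zeros on $\Lambda$ with probability close to $1$. These zeros include $X\cap\Lambda$, so the second attempt succeeds with probability bounded away from zero.
\end{proof}

\section{Application to subresultants}\label{s4}

We begin with a rewriting of \eqref{sylv} that does not depend on the multiplicities. Let $f,g\in\K[y]$ be monic and coprime, with $m=\deg f$. Let $c_l$ be the coefficient of $y^{m-1}$ in $y^lg^{-1}\bmod f$.

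\begin{lemma}\label{short}
Let $1\le k<\min\{\deg f,\deg g\}$, and set
$$f_0=y^{2k+1},\qquad g_0=f_0+\Big(\Big(1+\sum_{l<2k}c_ly^{2k-l}\Big)^{-1}\bmod f_0\Big).$$
Then $\Sres_k(f,g)=(-1)^{k(m-k)}\Res(f,g)\,\Sres_k(f_0,g_0)$.
\end{lemma}

\begin{proof}
We first show the classical identity
\begin{equation}\label{hankel}
\Sres_k(f,g)=(-1)^{k(m-k)+\binom k2}\Res(f,g)\det\big(yc_{i+j}-c_{i+j+1}\big)_{0\le i,j<k}.
\end{equation}
After multiplication by a power of $\Res(f,g)$, it is a polynomial identity over $\Z$ in the coefficients of $f$ and $g$. So we may assume that the roots of $f$ are simple, and then $c_l=\sum_{a\in\Omega}a^l/(f'(a)g(a))$. Let $\Delta(\Omega')$ be the Vandermonde determinant of $\Omega'$. The term of \eqref{sylv} indexed by $\Omega'$ equals
$$(-1)^{\binom k2}\Res(f,g)\,\Delta(\Omega')^2\prod_{a\in\Omega'}\frac{y-a}{f'(a)g(a)},$$
and \eqref{hankel} follows from the Cauchy--Binet formula.

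The pair $(f_0,g_0)$ has resultant $1$, and it has the same numbers $c_0,\dots,c_{2k-1}$ as $(f,g)$. Applying \eqref{hankel} to both pairs proves the lemma, because $k(k+1)$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{biv}]
As before, we may enlarge the field so that it has at least $Cd^4$ elements.

(1) Let $m_1,m_2$ be the degrees of $f,g$ in $y$. If one of them is zero, the resultant is a power of a univariate polynomial, so assume that both are positive. For all but $O(d^2)$ values of $c$, the polynomials $f(x,c)$ and $g(x,c)$ are nonzero and coprime. Find such a $c$ by random trials, and replace $f,g$ by $y^{m_1}f(x,c+1/y)$ and $y^{m_2}g(x,c+1/y)$. This multiplies the resultant by $(-1)^{m_1m_2}$. The new polynomials are coprime, have total degrees at most $2d$, and have coprime leading coefficients in $y$. Hence
$$\Res_y(f,g)=\gamma\prod_\xi(x-\xi_1)^{\mu(\xi)}$$
for a constant $\gamma$, where $\xi=(\xi_1,\xi_2)$ runs over the affine common zeros.

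Apply Theorem~\ref{solve} to the homogenizations, with $W_3$ the homogenizing coordinate. Let $\chi_1$ be the largest divisor of $\chi$ that is coprime to $W_3$. The product above is the characteristic polynomial of $W_1/W_3$ in $\K[T]/(\chi_1)$. It is computed by Proposition~\ref{ops}, with $n=1$ and degree at most $4d^2$. Finally, $\gamma$ is found from one univariate resultant, at a value of $x$ where neither the product nor the leading coefficients vanish.

(2) Take $(x_1,x_2)=(y,x)$ and $D=d_1d_2$. The homogenizations of $f$ and $g$ are in normal position, with $r_1=1$, and $\Res_y(f,g)=r_2\chi_x(x)$.

For $v\in\K[x,y]$, let $c(v)\in\K(x)$ be the coefficient of $y^{d_1-1}$ in $vg^{-1}\bmod f$, expanded in powers of $1/x$. We claim that the coefficient of $x^{-1}$ in $c(v)$ is $\lambda_2(v)$. This coefficient vanishes on multiples of $f$. It also vanishes on multiples of $g$, for which $c(v)$ is a polynomial. Now let $\deg v\le e$, and let $u$ be the component of degree $e$ of $v$. Substitute $y=x\eta$ and work over $\K[[1/x]]$, where $x^{-d_2}g$ is invertible modulo the monic polynomial $x^{-d_1}f$. This gives
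$$c(v)=x^{e-\rho_2-1}\big(\lambda_1(b_1\cdot u|_{x=1})+O(1/x)\big).$$
Taking $e=\rho_2$ and comparing with \eqref{lambda} proves the claim.

For $l<2k$ we have $l\le\rho_2$, so the last display also shows that $c_l=c(y^l)$ has no polynomial part. Therefore
$$c_l=\sum_{t\ge0}\lambda_2(y^lx^t)\,x^{-t-1}.$$
The product $\Res_y(f,g)\,c_l$ is a polynomial of degree less than $D$. So $2k$ applications of Proposition~\ref{ops}(2) give the rational functions $c_0,\dots,c_{2k-1}$.

The subresultant has degree at most $D$ in $x$. Choose $D+1$ values of $x$ at which the resultant does not vanish, and evaluate the resultant and the $c_l$ at them. At each value, Lemma~\ref{short} and the fast subresultant algorithm \cite{Lec} give the specialization of $\Sres_k(f,g)$ with $\Ot(k)$ operations. Interpolating its $k+1$ coefficients costs $\Ot(kD)$ operations.
\end{proof}

\section{Comparisons with previous results}\label{s5}

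\subsection{Two variables}
Evaluation and interpolation compute a bivariate resultant, or any one subresultant, with $\Ot(d^3)$ field operations; see \cite{GG,Lec}. Villard \cite{Vil18} lowered the exponent for generic resultants. Van der Hoeven and Larrieu \cite{HLa} gave a softly linear reduction modulo generic bivariate ideals, and van der Hoeven and Lecerf \cite{HLres} deduced an almost linear algorithm for generic resultants over finite fields.

The work closest to ours is \cite{Vil23}. There Villard combines a fast division based on Sylvester matrices with the method of \cite{KU}. He obtains the elimination ideal of any two coprime polynomials in almost linear time, and the resultant when the Sylvester matrix has a single nontrivial invariant factor. Our strategy follows his, and for $j=2$ Proposition~\ref{div} plays the role of his division. Theorem~\ref{biv}(1) removes the condition on the invariant factors. On the other hand, his bound is stated in terms of the two partial degrees, and ours in terms of the total degree.

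\subsection{More variables}
Canny, Kaltofen and Lakshman \cite{CKL} compute resultants in time softly quadratic in the size of Macaulay's matrix, that is, $\Ot(d^{2n})$ for fixed $n$. Building on the Kronecker solver \cite{GLS}, van der Hoeven and Lecerf \cite{HLexp} solve sufficiently generic systems over finite fields in time nearly quadratic in the number of solutions. Andrews, Garg and Schost \cite{AGS} give circuits of constant depth for the resultant, which is a result on parallel complexity. We know of no earlier almost linear bound for any $n\ge3$, even for generic input.

Several steps of Section~\ref{s3} are adapted from earlier work. The proof of Proposition~\ref{ops}(1) is the reduction of \cite{KU}, which Poteaux and Schost \cite{PS} extended to triangular sets. Computing projections of powers by transposition goes back to Shoup \cite{Sho}, and the parametrization in Theorem~\ref{solve} follows \cite{Rou,BSS}. These methods need fast arithmetic in the quotient algebra. The new point is that Proposition~\ref{div} supplies this arithmetic for every complete intersection in normal position, using only one inverse from each lower level of the tower.

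\subsection{What remains open}
Our bounds are asymptotic in $d$ for fixed $n$, and we make no claim about practical efficiency or about growing $n$. Theorem~\ref{solve} does not cover affine systems with a component of positive dimension at infinity. Over arbitrary fields, the exponent in Theorem~\ref{alg} comes only from items (1) and (2) of Proposition~\ref{ops}, and we do not know how to bring it close to $1$.

\begin{thebibliography}{DKSV19}

\bibitem[AGS26]{AGS} R. Andrews, A. Garg, \'E. Schost. \emph{Hilbert's Nullstellensatz is in the counting hierarchy.} arXiv:2602.17904.

\bibitem[BGPS05]{BGPS} A. Bostan, L. Gonz\'alez-Vega, H. Perdry, \'E. Schost. \emph{From Newton sums to coefficients: complexity issues in characteristic $p$.} MEGA 2005.

\bibitem[BSS03]{BSS} A. Bostan, B. Salvy, \'E. Schost. \emph{Fast algorithms for zero-dimensional polynomial systems using duality.} Appl. Algebra Engrg. Comm. Comput. 14 (2003).

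\bibitem[BK78]{BK} R. P. Brent, H. T. Kung. \emph{Fast algorithms for manipulating formal power series.} J. ACM 25 (1978).

\bibitem[BCS97]{BCS} P. B\"urgisser, M. Clausen, M. A. Shokrollahi. \emph{Algebraic Complexity Theory.} Springer, 1997.

\bibitem[CKL89]{CKL} J. Canny, E. Kaltofen, Y. N. Lakshman. \emph{Solving systems of non-linear polynomial equations faster.} ISSAC 1989.

\bibitem[CK91]{CK} D. G. Cantor, E. Kaltofen. \emph{On fast multiplication of polynomials over arbitrary algebras.} Acta Inform. 28 (1991).

\bibitem[CLO05]{CLO} D. Cox, J. Little, D. O'Shea. \emph{Using Algebraic Geometry.} 2nd ed., Springer, 2005.

\bibitem[DKSV19]{DKSV} C. D'Andrea, T. Krick, A. Szanto, M. Valdettaro. \emph{Closed formula for univariate subresultants in multiple roots.} Linear Algebra Appl. 565 (2019); arXiv:1612.05160.

\bibitem[GG13]{GG} J. von zur Gathen, J. Gerhard. \emph{Modern Computer Algebra.} 3rd ed., Cambridge University Press, 2013.

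\bibitem[GLS01]{GLS} M. Giusti, G. Lecerf, B. Salvy. \emph{A Gr\"obner free alternative for polynomial system solving.} J. Complexity 17 (2001).

\bibitem[Hoe02]{Hoe} J. van der Hoeven. \emph{Relax, but don't be too lazy.} J. Symbolic Comput. 34 (2002).

\bibitem[HLa19]{HLa} J. van der Hoeven, R. Larrieu. \emph{Fast Gr\"obner basis computation and polynomial reduction for generic bivariate ideals.} Appl. Algebra Engrg. Comm. Comput. 30 (2019).

\bibitem[HL21a]{HLres} J. van der Hoeven, G. Lecerf. \emph{Fast computation of generic bivariate resultants.} J. Complexity 62 (2021).

\bibitem[HL21b]{HLexp} J. van der Hoeven, G. Lecerf. \emph{On the complexity exponent of polynomial system solving.} Found. Comput. Math. 21 (2021).

\bibitem[Jou91]{Jou} J.-P. Jouanolou. \emph{Le formalisme du r\'esultant.} Adv. Math. 90 (1991).

\bibitem[KU11]{KU} K. S. Kedlaya, C. Umans. \emph{Fast polynomial factorization and modular composition.} SIAM J. Comput. 40 (2011).

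\bibitem[Lec19]{Lec} G. Lecerf. \emph{On the complexity of the Lickteig--Roy subresultant algorithm.} J. Symbolic Comput. 92 (2019).

\bibitem[PS13]{PS} A. Poteaux, \'E. Schost. \emph{Modular composition modulo triangular sets and applications.} Comput. Complexity 22 (2013).

\bibitem[Rou99]{Rou} F. Rouillier. \emph{Solving zero-dimensional systems through the rational univariate representation.} Appl. Algebra Engrg. Comm. Comput. 9 (1999).

\bibitem[SS75]{SS} G. Scheja, U. Storch. \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten.} J. Reine Angew. Math. 278/279 (1975).

\bibitem[Sho94]{Sho} V. Shoup. \emph{Fast construction of irreducible polynomials over finite fields.} J. Symbolic Comput. 17 (1994).

\bibitem[Syl1853]{Syl} J. J. Sylvester. \emph{On a theory of the syzygetic relations of two rational integral functions.} Philos. Trans. Roy. Soc. London 143 (1853), 407--548.

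\bibitem[Vil18]{Vil18} G. Villard. \emph{On computing the resultant of generic bivariate polynomials.} ISSAC 2018.

\bibitem[Vil23]{Vil23} G. Villard. \emph{Elimination ideal and bivariate resultant over finite fields.} ISSAC 2023.

\end{thebibliography}

\appendix
\section{}

\subsection{Proof of Lemma~\ref{eval}}
The argument is that of \cite{KU}, and it simplifies because $m$ is fixed. For points $\alpha_1,\dots,\alpha_N$, the transposed map sends weights $(w_i)$ to the sums $\sum_iw_i\alpha_i^{\nu}$, for $\nu\in\{0,\dots,\delta-1\}^m$. In both problems, each output is a sum of at most $M=\delta^m+N$ products of at most $m\delta$ input entries. In this proof, $\Ot$ also hides powers of $\log M$ and $\log\log|R|$.

Put $r=p^\kappa$ and $s=\deg\tilde\varphi$. Lift the entries to polynomials in $\Z[Z]$ of degree less than $s$, with coefficients in $[0,r)$. The lifted outputs have degree less than $m\delta s$ and nonnegative coefficients bounded by $M(rs)^{m\delta}$. Substitute for $Z$ the least power of $2$ above this bound. It now suffices to solve the problem over $\Z$, with outputs of $L=\Ot(\delta^2\log|R|)$ bits.

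We solve this integer problem modulo every prime $\pi$ up to a suitable bound $O(L)$. The reductions and the Chinese remaindering cost $\Ot(L)$ per entry. For each $\pi$, lift the residues to $[0,\pi)$. This gives a new integer problem, with outputs of $L'=\Ot(\delta)$ bits, which we solve in the same way modulo the primes $\pi'=O(L')$.

Modulo $\pi'$, all the points lie in the grid $\F_{\pi'}^m$, of size $\Ot(\delta^m)$. We evaluate the polynomial on the whole grid, one variable at a time, with $\Ot(\delta^{m+1})$ operations, and we look up the $N$ values. For the transposed problem, we add the weights that fall on each grid point and then form the sums one variable at a time. There are $O(LL')$ pairs $(\pi,\pi')$, so the total cost is
$$\Ot\big(LL'(\delta^{m+1}+N)\big)=\Ot\big(\delta^4(\delta^m+N)\log|R|\big).\qed$$

\subsection{Proof of Lemma~\ref{newton}}
Let $P=\det(1-TM)$ and $S=\sum_{k\ge1}\Tr(M^k)T^k$, so that $TP'/P=-S$. Suppose that $P$ is known modulo $T^s$ and $p^{\kappa'}$, and let $\tilde P$ be this truncation. Over $R/p^{\kappa'}R$, write $P=\tilde P(1+Y)$ with $Y=\sum_{k\ge s}y_kT^k$. Then
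$$TY'\equiv-S-T\tilde P'/\tilde P\pmod{T^{2s}}.$$
So $\Ot(s)$ ring operations give $ky_k$ for $s\le k<2s$ and $k\le D$. The $p$-adic valuation of such a $k$ is at most $\nu=\lfloor\log_pd^n\rfloor$. We therefore obtain $P$ modulo $T^{\min\{2s,D+1\}}$ and $p^{\kappa'-\nu}$. Starting from $s=1$ and $\kappa'=\kappa$, at most $\lceil\log_2(d^n+1)\rceil$ steps are needed. By the choice of $\kappa$, they determine $P$ modulo $p$. Reversing $P$ gives the characteristic polynomial.\qed

\end{document}
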